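\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath, amsthm, amssymb, amsfonts}
\usepackage{mathrsfs}
\usepackage{enumerate}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\DD}{\mathscr{D}}
\newcommand{\NN}{\mathscr{N}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\YY}{\mathscr{Y}}
\newcommand{\Sfr}{\mathfrak{S}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\coker}{\operatorname{coker}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}

\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\usepackage{hyperref}
\begin{document}

\title[The coherent torsion of simply connected families]{The coherent torsion of simply connected families in mixed characteristic}
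\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $R$ be a complete discrete valuation ring of mixed characteristic $(0,p)$ with algebraically closed residue field, uniformizer $\pi$ and absolute ramification index $e$. We determine which modules occur as the torsion in $H^2(X,\OO_X)$ for a smooth projective $R$-scheme $X$ with simply connected geometric generic fiber: they are exactly the finitely generated modules killed by $\pi^c$, where $c$ is the largest integer with $c(p-1)<e$. We also give the optimal exponent when the abelianized fundamental group is finite. Moreover, every finite connected commutative group scheme is the fundamental group scheme of a smooth reduction of a simply connected surface.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A smooth projective variety may gain cohomology under reduction modulo $p$. Let $R$ be a complete discrete valuation ring with fraction field $K$ of characteristic zero, algebraically closed residue field $k$ of characteristic $p$, uniformizer $\pi$ and absolute ramification index $e$. By a \emph{family} we mean a smooth projective $R$-scheme $X$ with geometrically connected fibers. We write $T(X)$ for the torsion submodule of $H^2(X,\OO_X)$. The number of its cyclic summands is the amount by which $h^1(\OO)$ jumps on the closed fiber.

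Such torsion can come from $p$-torsion in the fundamental group of the generic fiber, as for quotients by $\mu_p$. It can also come from ramification. Raynaud \cite{Raynaud1979} proved that $\operatorname{Pic}^\tau_{X/R}$ is flat for $e<p-1$ and that it is not flat in general, and Suh \cite{Suh} constructed surfaces on which $h^1(\OO)$ jumps by a prescribed amount. Bhatt, Morrow and Scholze \cite{BMS} found a family with torsion in the second crystalline cohomology but none in the second \'etale cohomology. Li and Liu \cite{LiLiu} generalized this example and bounded the underlying torsion in prismatic cohomology, and Gabber and Li \cite{GabberLi} bounded crystalline torsion in terms of \'etale torsion, degree and ramification. In all of these examples the generic fiber has a non-trivial fundamental group. This leaves two questions, to which we know no answer in the literature: How large can $T(X)$ be for a given $e$? And can it be non-zero if the generic fiber is simply connected? We answer the second one, and the first one whenever the generic fiber has irregularity zero. The answers involve the number
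\[
c=\Big\lceil \frac{e}{p-1}\Big\rceil-1,
\]
the largest integer with $c(p-1)<e$.

Section~\ref{Sec:Basics} contains the notation and the five-term sequence by which we compute torsion. In Section~\ref{Sec:Bound}, we bound $T(X)$ by sharpening an argument of Li and Liu. The next three sections show that nothing is lost in this bound. We construct gerbes over Kummer varieties in Section~\ref{Sec:Kummer}, replace them by projective schemes in Section~\ref{Sec:Approx}, and insert explicit group schemes in Section~\ref{Sec:Realize}. The outcome is:

\begin{thm*}
(See \ref{Thm:Bound} and \ref{Thm:Main}) Let $d\ge 2$ and $m\ge0$.
\begin{enumerate}[(i)]
\item A finitely generated $R$-module is isomorphic to $T(X)$ for some family $X$ of relative dimension $d$ with simply connected geometric generic fiber if and only if it is killed by $\pi^c$.
\item If the maximal abelian pro-$p$ quotient of $\pi_1(X_{\bar K})$ is killed by $p^m$, then $T(X)$ is killed by $p^m\pi^c$. This exponent is attained in relative dimension $d$.
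\end{enumerate}
\end{thm*}

The theorem holds for every $p$, and $R$ is not enlarged. In particular, a simply connected surface over $K$ can have a smooth reduction with $H^1(\OO)\ne0$ exactly when $e\ge p$.

As in \cite{BMS}, Section~2.1, the examples start from a homomorphism of finite flat group schemes which is an isomorphism only on the generic fiber. There, it is used to push forward a torsor. We push forward a gerbe instead, and this is what kills the fundamental group. The closed fiber is then simply connected as well, by Grothendieck's specialization theorem. In Section~\ref{Sec:Nori}, we show that this is the only restriction on a finite commutative fundamental group scheme in the sense of Nori:

\begin{thm*}
(See \ref{Thm:Nori}) Let $d\ge2$ and let $G$ be a finite commutative group scheme over $k$. Then $G$ is connected if and only if there is a family of relative dimension $d$ over a finite extension of $R$ whose geometric generic fiber is simply connected and whose closed fiber has fundamental group scheme $G$.
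\end{thm*}

\section{Basics and the five-term sequence} \label{Sec:Basics}

In the first subsection, we express $T(X)$ through first cohomology groups. The second one collects facts on finite flat group schemes, and the third one relates the two.

\subsection{Families and their torsion}

We keep the notation of the introduction and put $S=\Spec(R)$ and $R_n=R/\pi^n$. A subscript $n$ denotes base change to $R_n$. The symbol $\pi_1$ stands for the \'etale fundamental group, and cohomology with values in a group scheme is taken in the fppf topology.

\begin{lem} \label{Lem:TorsionH1}
For every family $X$, there is a surjection $H^1(X_n,\OO)\to T(X)[\pi^n]$. It is bijective if $\pi_1(X_{\bar K})$ is finite.
\end{lem}
\begin{proof}
Multiplication by $\pi^n$ on $\OO_X$ gives the exact sequence
\[
0\longrightarrow H^1(X,\OO)/\pi^n\longrightarrow H^1(X_n,\OO)\longrightarrow T(X)[\pi^n]\longrightarrow0.
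\]
As $H^0(X_k,\OO)=k$, the module $H^1(X,\OO)$ is torsion free. If $\pi_1(X_{\bar K})$ is finite, it has rank zero by Hodge theory.
\end{proof}

\subsection{Finite flat group schemes}

Finite flat group schemes over $S$ will \emph{always be commutative and of $p$-power order}. Each of them is a closed subgroup of a projective abelian scheme by a theorem of Raynaud, see \cite{BBM}, Th\'eor\`eme~3.1.1.

For a group scheme $H$ over $S$, let $\omega_H$ be the conormal module of the zero section. If $H$ is finite flat, $\omega_H$ has finite length. For any homomorphism $\psi\colon H\to H'$ we have
\[
\omega_{\ker\psi}=\coker(\omega_{H'}\to\omega_H),
\]
whether or not the kernel is flat. Let $G^\vee$ denote the Cartier dual of a finite flat group scheme $G$. Homomorphisms from $G$ to $\Ga$ are the tangent vectors of $G^\vee$ at the origin, so that
\begin{equation} \label{Eq:Lie}
\Hom_{R_n}(G_n,\Ga)=\Hom_R(\omega_{G^\vee},R_n).
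\end{equation}

\subsection{The five-term sequence of a gerbe}

Zimmermann \cite{Zimmermann}, Proposition~1.2, reads off the torsion in coherent cohomology from the five-term sequence of an \'etale Galois covering. We use the corresponding sequence for a gerbe. Its third term is the first cohomology of the band with trivial coefficients. For the language of gerbes we refer to \cite{Giraud}, Chapter~IV.

\begin{prop} \label{Prop:FiveTerm}
Let $G$ be a finite flat group scheme over $S$, let $Y$ be an $S$-scheme and $\YY\to Y$ a $G$-gerbe with class $\xi\in H^2(Y,G)$. For every commutative group scheme $J$ over $Y$ there is an exact sequence, functorial in $J$,
\[
0\longrightarrow H^1(Y,J)\longrightarrow H^1(\YY,J)\longrightarrow\Hom_Y(G_Y,J)\longrightarrow H^2(Y,J),
\]
in which the last map sends $\chi$ to $\chi_\ast\xi$.
\end{prop}
\begin{proof}
A $J$-torsor on $\YY$ is a $Y$-morphism $\YY\to BJ$. It induces a homomorphism $\chi\colon G_Y\to J$ on automorphism groups, which defines the middle map. The torsors with $\chi=0$ are those which descend to $Y$, and they do so uniquely. In general, a morphism $\YY\to BJ$ inducing $\chi$ is the same as a morphism of $J$-gerbes $\chi_\ast\YY\to BJ$. Such a morphism exists if and only if $\chi_\ast\xi=0$.
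\end{proof}

\section{Bounding the torsion} \label{Sec:Bound}

Let $X$ be a family and $\hat X$ its $p$-adic completion. Put $\Sfr=W(k)[[u]]$, with the Frobenius lift $\varphi$ given by $\varphi(u)=u^p$. Note that $\varphi$ is finite and flat. If $E$ is the minimal polynomial of $\pi$ over $W(k)$, then $R=\Sfr/E$ and $E\equiv u^e$ modulo $p$.

Let $\DD$ be the prismatic complex of $\hat X$ relative to $(\Sfr,E)$. It is a complex of \'etale sheaves of $\Sfr$-modules with cohomology in degrees $\ge0$. Quotients of complexes by $p^n$ or $E$ are derived quotients, and $H^i(-)$ denotes hypercohomology on $\hat X$. We need the following results of Bhatt and Scholze, see \cite{BS}, Theorems~1.8 and~15.3, and also \cite{BMS}, Theorem~1.8:
\begin{enumerate}[(P1)]
\item $\mathscr H^i(\DD/E)\simeq\Omega^i_{\hat X/R}$ for all $i$.
\item $\varphi^\ast\DD\simeq L\eta_E\DD$.
\item The $\Sfr$-module $H^i(\DD/p^n)$ is finitely generated. After tensoring with a faithfully flat algebra over $(\Sfr/p^n)[1/u]$, it is isomorphic to the scalar extension of $H^i_{\text{\'et}}(X_{\bar K},\ZZ/p^n)$.
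\end{enumerate}

By (P1), the sheaf $\mathscr H^0(\DD)$ has no $E$-torsion. Truncating a flat resolution, we may thus represent $\DD$ by a complex in degrees $\ge0$ whose terms have no $E$-torsion. Then $L\eta_E\DD$ is the subcomplex $\eta\DD$ with
\[
(\eta\DD)^i=\{\,x\in E^i\DD^i\mid dx\in E^{i+1}\DD^{i+1}\,\}.
\]
Define a subcomplex $\NN\subset\eta\DD$ by $\NN^0=E\DD^0$ and $\NN^i=(\eta\DD)^i$ for $i\ge1$. It is the first step of the Nygaard filtration. By construction,
\begin{equation} \label{Eq:Nygaard}
E\cdot\eta\DD\subset\NN\subset E\DD\qquad\text{and}\qquad\eta\DD/\NN=\mathscr H^0(\DD/E)=\OO_{\hat X}.
\end{equation}
The following lemma and the inequality $s(p-1)\le e$ in the one after it are the argument of \cite{LiLiu}, Theorem~3.3, in degree two. What we add is the treatment of the case of equality.

\begin{lem} \label{Lem:Injective}
There is an $\Sfr$-linear injection $H^2(\NN/p^n)\to H^2(\DD/p^n)$.
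\end{lem}
\begin{proof}
Let $\mathscr C=E\DD/\NN$. As $E\DD\simeq\DD$, it suffices to show that $\mathscr C/p^n$ has cohomology sheaves only in degrees $\ge2$. We have $\mathscr C^0=0$. A local section $x\in E\DD^1$ with $dx\in\NN^2$ lies in $\NN^1$, so $\mathscr H^1(\mathscr C)=0$.

A local section of $\mathscr H^2(\mathscr C)$ is represented by some $x\in E\DD^2$ with $dx\in E^3\DD^3$. Taking the class of $x$ defines a map
\[
\mathscr H^2(\mathscr C)\longrightarrow\mathscr H^2(E\DD/E^2\DD)\simeq\Omega^2_{\hat X/R}.
\]
It is injective: if $x=dy+z$ with $y\in E\DD^1$ and $z\in E^2\DD^2$, then $dz=dx$ shows that $z\in\NN^2$. Hence $\mathscr H^2(\mathscr C)$ has no $p$-torsion, and the claim follows.
\end{proof}

\begin{lem} \label{Lem:Algebra}
Let $N\subset M$ be $k[[u]]$-modules of finite length. Let $\alpha\colon\varphi^\ast M\to N$ and $\beta\colon N\to\varphi^\ast M$ be linear maps with $\beta\alpha=u^e$. Then $u^c\ker\beta=0$.
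\end{lem}
\begin{proof}
We may assume $M\ne0$. Let $s$ be minimal with $u^sM=0$, and let $r=\dim_ku^{s-1}M$. Since $\varphi^\ast(k[[u]]/u^j)=k[[u]]/u^{pj}$, the space $u^{ps-1}\varphi^\ast M$ has dimension $r>0$ as well. On the other hand,
\[
u^{e+s}\varphi^\ast M\subset\beta(u^sN)=0.
\]
This gives $s(p-1)\le e$. If the inequality is strict, then $s\le c$ and we are done.

Otherwise $s=c+1$ and $e+s-1=ps-1$. So $\beta(u^{s-1}N)$ contains the $r$-dimensional space $u^{ps-1}\varphi^\ast M$, whereas $u^{s-1}N$ has dimension at most $r$. Thus $\beta$ is injective on $u^{s-1}N$, and $u^{s-1}\ker\beta=0$.
\end{proof}

\begin{thm} \label{Thm:Bound}
Let $X$ be a family such that the maximal abelian pro-$p$ quotient of $\pi_1(X_{\bar K})$ is killed by $p^m$. Then $T(X)$ is killed by $p^m\pi^c$.
\end{thm}
\begin{proof}
By Lemma~\ref{Lem:TorsionH1}, it is enough to show that $p^m\pi^c$ kills $H^1(X,\OO/p^n)$ for every $n$. From (P2) and \eqref{Eq:Nygaard} we get the exact sequence
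\[
\varphi^\ast H^1(\DD/p^n)\longrightarrow H^1(X,\OO/p^n)\overset{\partial}{\longrightarrow}H^2(\NN/p^n)\longrightarrow\varphi^\ast H^2(\DD/p^n).
\]

Consider the first term. By (P1), we have $H^0(\DD/(p^n,E))=R/p^n$, and $H^0(\DD/p^n)$ surjects onto this ring. So $H^1(\DD/p^n)$ has no $E$-torsion. In $\Sfr/p^n$, the elements $E$ and $u$ generate ideals with the same radical. Hence $H^1(\DD/p^n)$ embeds into $H^1(\DD/p^n)[1/u]$, which is killed by $p^m$ according to (P3). Therefore $p^m$ kills $\ker\partial$.

Let $I$ be the image of $\partial$, an $R$-module of finite length. Denote by $M\subset H^2(\DD/p^n)$ and $N\subset H^2(\NN/p^n)$ the submodules of elements killed by $p$ and by some power of $u$. Then $M$ has finite length, and $N$ embeds into $M$ by Lemma~\ref{Lem:Injective}. As $\varphi$ is flat, the analogous submodule of $\varphi^\ast H^2(\DD/p^n)$ is $\varphi^\ast M$. The maps $E\colon\eta\DD\to\NN$ and $\NN\subset\eta\DD$ induce maps $\alpha$ and $\beta$ as in Lemma~\ref{Lem:Algebra}, and $I[p]\subset\ker\beta$. So $\pi^c$ kills $I[p]=I[\pi^e]$. Because $c<e$, it kills $I$.
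\end{proof}

\section{Gerbes over Kummer varieties} \label{Sec:Kummer}

We turn to the examples. To control the last map in Proposition~\ref{Prop:FiveTerm}, we need a class of degree two on a simply connected family which no character annihilates. It will be a cup product on an abelian scheme, descended to a Kummer variety.

Let $G_0$ be a finite flat group scheme over $S$. Embed it into a projective abelian scheme $A'$, put $A=A'/G_0$, and let $a\in H^1(A,G_0)$ be the class of the torsor $A'\to A$. Choose an elliptic curve $C$ over $S$ with ordinary closed fiber and a generator $b$ of $H^1(C,\ZZ_p)=H^1(C_k,\ZZ_p)\simeq\ZZ_p$. We get the exterior product
\[
a\cup b\in H^2(A\times C,G_0).
\]

Put $\ell=2$ if $p$ is odd and $\ell=3$ if $p=2$. Let $B$ be the kernel of the sum $(A\times C)^\ell\to A\times C$. The group $\Delta=\ZZ/\ell$ acts on $B$ by cyclic permutation, and a generator $\delta$ satisfies
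\begin{equation} \label{Eq:Norm}
1+\delta+\dots+\delta^{\ell-1}=0.
\end{equation}
The fixed scheme is $(A\times C)[\ell]$, a disjoint union of sections. We blow it up. For $\ell=2$, the new fixed scheme is the exceptional divisor. For $\ell=3$, the tangent space at a fixed section splits into two eigenspaces, with eigenvalues the primitive cube roots of unity $\zeta$ and $\zeta^2$. The new fixed scheme consists of their projectivizations. As $\zeta^2/\zeta=\zeta$ and $\zeta/\zeta^2=\zeta^2$, the element $\delta$ acts by a scalar on each normal bundle, and we blow up the fixed scheme once more.

In both cases we arrive at a family $\tilde B$ on which the fixed scheme is a smooth relative divisor. Since $\ell$ is invertible, the quotient $Y=\tilde B/\Delta$ is a family, its formation commutes with base change, and $\rho\colon\tilde B\to Y$ is finite and flat.

\begin{lem} \label{Lem:Kummer}
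We have $\pi_1(Y_{\bar K})=1$, $H^0(Y_k,\Omega^1)=0$ and $H^1(Y_n,\OO)=0$ for all $n$.
\end{lem}
\begin{proof}
For the first claim we may work over the complex numbers. Then $Y$ is the quotient of the universal covering of $\tilde B$ by $\Lambda\rtimes\Delta$, where $\Lambda$ is the period lattice of $B$. By \cite{Armstrong}, its fundamental group is the quotient of $\Lambda\rtimes\Delta$ by the subgroup generated by the elements with a fixed point. As $1$ is not an eigenvalue of $\delta$, every element outside $\Lambda$ has a fixed point on the universal covering of $B$, and hence on that of $\tilde B$. These elements generate the group.

The other two groups embed into $H^0(B_k,\Omega^1)^\Delta$ and $H^1(B_n,\OO)^\Delta$. Endomorphisms of $B$ act additively on $H^0(\Omega^1)$ and $H^1(\OO)$, so the invariants vanish by \eqref{Eq:Norm}.
\end{proof}

\begin{prop} \label{Prop:Class}
There is a class $\xi_0\in H^2(Y,G_0)$ with the following properties:
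\begin{enumerate}[(i)]
\item It vanishes on a finite flat covering $Y'\to Y$ with $Y'$ smooth over $S$.
\item If $\chi\in\Hom_{R_n}(G_{0,n},\Ga)$ is non-zero, so is $\chi_\ast\xi_0\in H^2(Y_n,\OO)$.
\item If $\chi\in\Hom(G_0(\bar K),\QQ_p/\ZZ_p)$ is non-zero, so is $\chi_\ast\xi_0\in H^2(Y_{\bar K},\QQ_p/\ZZ_p)$.
\end{enumerate}
\end{prop}
\begin{proof}
We first check that $H^2(Y,G_0)=H^2(\tilde B,G_0)^\Delta$. Flat and \'etale cohomology agree for smooth group schemes, see \cite{Milne}, Chapter~III, Theorem~3.9. So the cohomology of $G_0$ is the \'etale hypercohomology of the complex $[A'\to A]$. It is killed by a power of $p$, so we may tensor this complex with $\ZZ[1/\ell]$. The functor $\rho_\ast$ is exact on \'etale sheaves. Moreover, $(\rho_\ast A)^\Delta=A$ and $(\rho_\ast A')^\Delta=A'$ on the \'etale site of $Y$, because $Y$ is the quotient. After inverting $\ell$, the invariants form a direct summand, and the equality follows.

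Let $\theta\in H^2(B,G_0)$ be the sum of the pullbacks of $a\cup b$ along the $\ell$ projections. It is $\Delta$-invariant, so its pullback to $\tilde B$ equals $\rho^\ast\xi_0$ for a unique class $\xi_0$. Let $q$ be the order of $G_0$. For $Y'$ we take a finite \'etale covering of $\tilde B$ on which all $\ell$ pullbacks of $b$ vanish modulo $q$. This proves (i).

Define $j\colon A\times C\to B$ by
\[
j(x,y)=\begin{cases}\big((x,y),(-x,-y)\big)&\text{if }\ell=2,\\ \big((x,y),(-x,0),(0,-y)\big)&\text{if }\ell=3.\end{cases}
\]
Then $j^\ast\theta$ equals $2(a\cup b)$ in the first case and $a\cup b$ in the second. Pullback along a blowing up with smooth center is injective on the cohomology groups in (ii) and (iii). So it remains to show that $\chi_\ast a\cup b\ne0$ for $\chi\ne0$.

A trivialization of $\chi_\ast a$ is a function $h$ on $A'_n$, respectively a locally constant function on $A'_{\bar K}$, with $h(x+g)=h(x)+\chi(g)$. As $h$ would be constant, we have $\chi_\ast a\ne0$. By Artin--Schreier theory, $b$ has non-zero image in $H^1(C_k,\OO)$, so it maps to a basis of $H^1(C_n,\OO)$. Since $\pi_1(C_{\bar K})\to\pi_1(C_k)$ is surjective, $b$ is also part of a basis of $H^1(C_{\bar K},\ZZ_p)$. In both cases, the K\"unneth formula gives $\chi_\ast a\cup b\ne0$.
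\end{proof}

\section{Passing from gerbes to projective schemes} \label{Sec:Approx}

The aim of this section is the following existence result.

\begin{thm} \label{Thm:Construction}
Let $\iota\colon G_0\to G$ be a homomorphism of finite flat group schemes over $S$, with Cartier dual $\iota^\vee$. For every $d\ge2$ there is a family $X$ of relative dimension $d$ with
\[
\pi_1(X_{\bar K})\simeq G(\bar K)/\iota(G_0(\bar K))\qquad\text{and}\qquad T(X)\simeq\omega_{\ker\iota^\vee}.
\]
\end{thm}

Take $Y$, $Y'$ and $\xi_0$ as in Section~\ref{Sec:Kummer}, and let $g\colon\YY\to Y$ be a $G$-gerbe with class $\xi=\iota_\ast\xi_0$. We will find $X$ as a complete intersection in a projective bundle over $\YY$. This is the method of Godeaux and Serre \cite{Serre}, which was applied to group schemes in \cite{Raynaud1979} and to stacks in \cite{KreschVistoli}.

As $\xi$ vanishes on $Y'$, there is a $Y$-morphism $h\colon Y'\to\YY$. It is finite, flat and surjective. Consider the vector bundles $\mathscr V=h_\ast\OO_{Y'}$ and $\mathscr W=(\mathscr V\oplus\OO)^{\oplus(d+1)}$ on $\YY$. Let $\PP\to\YY$ be the bundle of lines in $\mathscr W$, and let $t$ be the relative dimension of $\PP$ over $S$. Denote by $U\subset\PP$ the open substack of points with trivial stabilizer.

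\begin{lem} \label{Lem:Free}
The complement of $U$ has codimension at least $d+1$ in every fiber of $\PP\to Y$.
\end{lem}
\begin{proof}
At a geometric point with field $\kappa$, the fiber $V$ of $\mathscr V$ is the ring of functions on a non-empty finite scheme with a free action of $G_\kappa$. Restriction to an orbit maps $V$ onto the regular representation. The latter is free of rank one over the group algebra $\OO(G_\kappa^\vee)$, and $G_\kappa$ acts freely on the open set of its generators. So $G_\kappa$ acts freely on a dense open subset of $V$.

A line in $(V\oplus\kappa)^{\oplus(d+1)}$ has trivial stabilizer as soon as a generator has one component in this open subset and one non-zero component in $\kappa$. Each of the two conditions fails in codimension at least $d+1$.
\end{proof}

Put $Q=\operatorname{Proj}_Y(g_\ast\operatorname{Sym}\mathscr W^\vee)$ and $P'=\PP\times_\YY Y'$. Then $P'$ is a projective bundle over $Y'$ with a $G$-action, and
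\[
\PP\times_YY'=[P'/G],\qquad Q\times_YY'=P'/G.
\]
By flat descent along $Y'\to Y$, we see that $Q$ is projective over $S$, that $\PP\to Q$ identifies $U$ with an open subscheme of $Q$, and that $U$ is smooth over $S$. We use the same letter for an invertible sheaf on $Q$ and its pullbacks.

\begin{lem} \label{Lem:Vanishing}
Every sufficiently high power $\LL$ of an ample sheaf on $Q$ satisfies $H^i(\PP_n,\LL^{-\nu})=0$ for all $i<t$ and all $\nu,n\ge1$.
\end{lem}
\begin{proof}
As $\PP$ is flat over $S$, we may assume $n=1$. Let $P^{(j)}$ be the $(j+1)$-fold fiber product of $P'_k$ over $\PP_k$. There is a spectral sequence
\[
H^i(P^{(j)},\LL^{-\nu})\Longrightarrow H^{i+j}(\PP_k,\LL^{-\nu}).
\]
Each $P^{(j)}$ is finite and flat over the smooth scheme $P'_k$, hence Cohen--Macaulay of pure dimension $t$. It is also finite over $Q$. Only the finitely many indices $j<t$ matter, so Serre duality and Serre vanishing give the claim.
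\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Construction}]
Embed $Q$ into a projective space over $S$ by a sheaf $\LL$ as in Lemma~\ref{Lem:Vanishing}, and put $r=t-d$. By Lemma~\ref{Lem:Free} and Bertini's theorem, $r$ general hyperplanes cut $Q_k$ in a smooth subscheme of $U_k$ of dimension $d$. Lift them to $R$ and let $X\subset Q$ be the resulting intersection. It is projective, contained in $U$ and smooth over $S$.

The Koszul complex resolves the ideal $\mathscr I$ of $X_n$ in $\PP_n$ by sums of the sheaves $\LL^{-1},\dots,\LL^{-r}$. Lemma~\ref{Lem:Vanishing} therefore gives $H^i(\PP_n,\mathscr I)=0$ for $i\le d$, so that
\[
H^i(X_n,\OO)=H^i(\PP_n,\OO)=H^i(\YY_n,\OO)\qquad\text{for }i\le1.
\]
In particular, $X$ is a family. We apply Proposition~\ref{Prop:FiveTerm} to $\YY_n\to Y_n$ and $J=\Ga$. Here $H^1(Y_n,\OO)=0$, and all homomorphisms $G\to\Ga$ over $Y_n$ are defined over $H^0(Y_n,\OO)=R_n$. By Proposition~\ref{Prop:Class}~(ii), the class $\chi_\ast\xi=(\chi\iota)_\ast\xi_0$ vanishes exactly if $\chi\iota=0$. Together with \eqref{Eq:Lie}, this yields
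\begin{equation} \label{Eq:H1}
H^1(X_n,\OO)=\{\,\chi\in\Hom_{R_n}(G_n,\Ga)\mid\chi\iota=0\,\}=\Hom_R(\omega_{\ker\iota^\vee},R_n).
\end{equation}

Next, we work over $\bar K$. The transversal linear sections of $Q$ of dimension $d$ which lie in $U$ form a smooth proper family over a connected base. So $X_{\bar K}$ has the same fundamental group as a general one. The latter is $\pi_1(U_{\bar K})$, by the Lefschetz theorem for general linear sections of dimension at least two of a smooth quasi-projective variety, see \cite{GM}, Part~II, Section~1.2. The complement of $U$ has codimension at least two in the smooth Deligne--Mumford stack $\PP_{\bar K}$, hence
\[
\pi_1(X_{\bar K})\simeq\pi_1(\PP_{\bar K})=\pi_1(\YY_{\bar K}).
\]
A covering of $\YY_{\bar K}$ on which $G(\bar K)$ acts trivially comes from $Y_{\bar K}$ and is trivial by Lemma~\ref{Lem:Kummer}. So this group is a quotient of $G(\bar K)$. By Proposition~\ref{Prop:FiveTerm} with $J=\QQ_p/\ZZ_p$ and Proposition~\ref{Prop:Class}~(iii), its characters are those $\chi$ with $\chi\iota=0$. This is the first assertion.

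Now Lemma~\ref{Lem:TorsionH1} and \eqref{Eq:H1} give $T(X)\simeq\Hom_R(\omega_{\ker\iota^\vee},R_n)$ for large $n$. As $\omega_{\ker\iota^\vee}$ has finite length, the second assertion follows.
\end{proof}

\section{Realizing the torsion by Raynaud's group schemes} \label{Sec:Realize}

It remains to write down homomorphisms whose kernels have the right conormal modules. We recall the following from \cite{Raynaud1974}, Corollaire~1.5.1. Let $s\ge1$, and let $\delta_i\in R$ for $i\in\ZZ/s$ be divisors of $p$. Then
\[
H(\delta)=\Spec\big(R[x_1,\dots,x_s]/(x_i^p-\delta_ix_{i+1})_{i\in\ZZ/s}\big)
\]
is a finite flat group scheme, even a scheme of $\mathbb F_{p^s}$-vector spaces, with zero section $x=0$. Suppose that $\delta'$ is a second such system, and that $\delta_i'=\lambda_i^p\delta_i\lambda_{i+1}^{-1}$ for some $\lambda_i\in K^\times$. Then $x_i'\mapsto\lambda_ix_i$ defines an isomorphism of group schemes $H(\delta)_K\to H(\delta')_K$.

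\begin{lem} \label{Lem:Raynaud}
For $1\le s\le c$, there is a homomorphism $\psi\colon H\to H'$ of finite flat group schemes over $S$ such that $\psi_K$ is an isomorphism and $\omega_{\ker\psi}\simeq R/\pi^s$.
\end{lem}
\begin{proof}
Take $\delta_1=\dots=\delta_{s-1}=1$ and $\delta_s=\pi^s$, which divides $p$ since $s<e$. Put $\lambda_i=\pi^{s+1-i}$ for $1\le i\le s$. Then
\[
\delta_i'=\lambda_i^p\delta_i\lambda_{i+1}^{-1}=\pi^{(p-1)(s+1-i)+1}\qquad\text{for }1\le i\le s.
\]
These elements divide $p$, precisely because $(p-1)s<e$. Let $H=H(\delta)$ and $H'=H(\delta')$. The substitution $x_i'\mapsto\lambda_ix_i$ defines a morphism $\psi\colon H\to H'$ over $S$. It is an isomorphism of groups over $K$, hence a homomorphism by flatness. Finally,
\[
\omega_{\ker\psi}=\bigoplus_{i\in\ZZ/s}R/(\delta_{i-1},\lambda_i)=R/(\delta_s,\lambda_1)=R/\pi^s.\qedhere
\]
\end{proof}

\begin{thm} \label{Thm:Main}
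Let $d\ge2$ and $m\ge0$.
\begin{enumerate}[(i)]
\item A finitely generated $R$-module $T$ is isomorphic to $T(X)$ for some family $X$ of relative dimension $d$ with $\pi_1(X_{\bar K})=1$ if and only if $\pi^cT=0$.
\item There is a family $X$ of relative dimension $d$ such that $\pi_1(X_{\bar K})$ is abelian and killed by $p^m$, and the annihilator of $T(X)$ is generated by $p^m\pi^c$.
\end{enumerate}
\end{thm}
\begin{proof}
The condition in (i) is necessary by Theorem~\ref{Thm:Bound}. Conversely, write $T$ as a sum of cyclic modules and let $\psi$ be the product of the corresponding homomorphisms from Lemma~\ref{Lem:Raynaud}. Then apply Theorem~\ref{Thm:Construction} to $\iota=\psi^\vee$.

For (ii), let $\psi\colon H\to H'$ be as in Lemma~\ref{Lem:Raynaud} with $s=c$. If $c=0$, take $H=H'=0$. Embed $H$ into a non-zero abelian scheme $A$ and write $\omega_{\ker\psi}=\omega_A/L$. Let $\psi_m$ be the composite
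\[
[p^m]^{-1}(H)\overset{p^m}{\longrightarrow}H\overset{\psi}{\longrightarrow}H'.
\]
Its kernel is $[p^m]^{-1}(\ker\psi)$, which has generic fiber $A_K[p^m]$ and conormal module $\omega_A/p^mL$. As $\omega_A$ is free and non-zero and $\omega_A/L\simeq R/\pi^c$, this module has annihilator $p^m\pi^cR$. Now apply Theorem~\ref{Thm:Construction} to $\iota=\psi_m^\vee$.
\end{proof}

\begin{ex}
For $R=W(k)[p^{1/p}]$ we have $e=p$ and $c=1$. Taking $T=k^{\oplus q}$, we obtain for every $q$ a simply connected surface over $K$ with a smooth reduction on which $h^1(\OO)=q$. Since the Euler characteristic is constant, the geometric genus jumps by $q$ as well. For $e\le p-1$ we have $c=0$, and no such surface exists for $q>0$.
\end{ex}

\section{Computing the fundamental group scheme of the closed fiber} \label{Sec:Nori}

Let $Z$ be a proper, reduced and connected $k$-scheme with a base point. Nori's fundamental group scheme $\pi^N(Z)$ is the profinite group scheme whose homomorphisms to a finite group scheme $H$ classify the pointed $H$-torsors over $Z$. Here $H$ need not be commutative. We start with a standard criterion for its vanishing.

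\begin{lem} \label{Lem:NoTorsors}
Let $Z$ be a normal projective variety over $k$ with smooth locus $V$. If $\pi_1(Z)=1$ and $H^0(V,\Omega_V^1)=0$, then every torsor over $Z$ under a finite group scheme $H$ is trivial.
\end{lem}
\begin{proof}
As $\pi_1(Z)=1$, the torsor reduces to the identity component of $H$. By induction on the order, it reduces further to the kernel of Frobenius. So let $H$ have height one, and let $\mathscr E$ be the sheaf of algebras on $Z$ which defines the torsor. The Frobenius pullback of the torsor is its pushout along the trivial map $H\to H^{(p)}$. Hence $F^\ast\mathscr E$ is a free sheaf.

On $V$, the canonical connection of $F^\ast\mathscr E$ differs from the trivial one by a matrix of global one-forms, so the two agree. By Cartier descent $\mathscr E$ is free on $V$, and by normality it is free on $Z$. Thus $\mathscr E=H^0(Z,\mathscr E)\otimes_k\OO_Z$ as an algebra, and the torsor has a section.
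\end{proof}

\begin{thm} \label{Thm:Nori}
Let $d\ge2$ and let $G$ be a finite commutative group scheme over $k$. Then $G$ is connected if and only if there is a family $X$ of relative dimension $d$ over a finite extension of $R$ with $\pi_1(X_{\bar K})=1$ and $\pi^N(X_k)\simeq G$.
\end{thm}
\begin{proof}
The specialization map $\pi_1(X_{\bar K})\to\pi_1(X_k)$ is surjective. So if $X$ exists, $G$ has no non-trivial \'etale quotient and is connected.

Conversely, let $G$ be connected and put $\gamma=\dim_k\operatorname{Lie}(G)$. By \cite{BiswasHolla}, Theorem~1.1, a smooth hypersurface section of sufficiently high degree in a smooth projective variety of dimension at least three has the same fundamental group scheme as the variety. Such a section lifts to $R$, and its generic fiber stays simply connected by the Lefschetz theorem. We may therefore assume $d\ge\gamma+3$.

Oort and Mumford \cite{OortMumford} showed that $G$ lifts to characteristic zero. Thus, in the scheme of finite type over $\ZZ$ which parametrizes the commutative and cocommutative Hopf algebra structures of the given rank, $G$ lies on a closed subscheme flat over $\ZZ$. After a finite extension of $R$, this gives a lifting $\tilde G$ over $R$. After a further one, all $\bar K$-points of $\tilde G$ are defined over $R$. They define a homomorphism $\iota\colon G_0\to\tilde G$ from a constant group. It is an isomorphism over $K$, and it is zero over $k$ since $G(k)=0$.

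We run the construction of Section~\ref{Sec:Approx} for $\iota$. As $\xi$ vanishes on $Y_k$, we have $\YY_k=Y_k\times BG$ and $\PP_k=[P/G]$ for a projective bundle $P\to Y_k$. The sheaf $\LL$ is ample on $P$. We choose it so positive that also
\begin{equation} \label{Eq:Extra}
H^i(P,\LL^{-\nu})=H^i(P,\Omega^1_P\otimes\LL^{-\nu})=0\qquad\text{for }i<t,\ \nu\ge1.
\end{equation}
The resulting family has $\pi_1(X_{\bar K})=1$. Let $Z\subset P$ be the preimage of $X_k$. It is a $G$-torsor over $X_k$, cut out in $P$ by a regular sequence of $r=t-d$ sections of $\LL$. As $Z\to X_k$ is a universal homeomorphism, $Z$ is connected and $\pi_1(Z)=\pi_1(X_k)=1$.

We claim that for general hyperplanes the singular locus of $Z$ has codimension at least three. At a closed point of $P$ over $U_k$, the tangent map to $U_k$ has a kernel of dimension $\gamma$, hence an image of dimension $t-\gamma$. Passing through the point imposes $r$ conditions on the hyperplanes. Their differentials on the image then form an arbitrary matrix of size $r\times(t-\gamma)$, and $Z$ is singular at the point exactly if this matrix has rank less than $r$. That imposes $t-\gamma-r+1=d-\gamma+1$ further conditions, and the claim follows. Being Cohen--Macaulay, $Z$ is normal.

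Let $V\subset Z$ be the smooth locus. By the claim, a vector bundle on $Z$ has the same $H^0$ and $H^1$ on $V$ as on $Z$. The Koszul complex, \eqref{Eq:Extra} and Lemma~\ref{Lem:Kummer} now give
\[
H^1(V,\LL^{-1})=0\qquad\text{and}\qquad H^0(V,\Omega^1_P|_V)=H^0(P,\Omega^1_P)=H^0(Y_k,\Omega^1)=0.
\]
The conormal sequence yields $H^0(V,\Omega^1_V)=0$, so Lemma~\ref{Lem:NoTorsors} applies to $Z$.

Consequently, a pointed torsor over $X_k$ under a finite group scheme $H$ has a unique pointed trivialization over $Z$. It is thus given by a cocycle $G\times Z\to H$. Since $H^0(Z,\OO)=k$ and $H$ is affine, these cocycles are the homomorphisms $G\to H$. Hence $\pi^N(X_k)\simeq G$.
\end{proof}

\begin{ex}
Take $d=2$ and $G=\alpha_p$. The geometric generic fiber is a simply connected surface, so its $p$-adic \'etale cohomology is torsion free and vanishes in odd degrees. On the closed fiber, the non-trivial $\alpha_p$-torsor gives a non-zero locally exact one-form, hence a non-zero class in $H^1_{\mathrm{dR}}(X_k)$. As the first Betti number is zero, $H^2_{\mathrm{crys}}(X_k/W(k))$ has torsion. So the phenomenon of \cite{BMS}, Section~2.1, already occurs for simply connected surfaces, in every residue characteristic.
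\end{ex}

\begin{thebibliography}{99}

\bibitem{Armstrong} M.~A. Armstrong, \emph{The fundamental group of the orbit space of a discontinuous group}, Proc. Cambridge Philos. Soc. 64 (1968), 299--301.

\bibitem{BBM} P.~Berthelot, L.~Breen and W.~Messing, \emph{Th\'eorie de Dieudonn\'e cristalline II}, Lecture Notes in Math. 930, Springer, 1982.

\bibitem{BMS} B.~Bhatt, M.~Morrow and P.~Scholze, \emph{Integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 128 (2018), 219--397.

\bibitem{BS} B.~Bhatt and P.~Scholze, \emph{Prisms and prismatic cohomology}, Ann. of Math. 196 (2022), 1135--1275.

\bibitem{BiswasHolla} I.~Biswas and Y.~I. Holla, \emph{Comparison of fundamental group schemes of a projective variety and an ample hypersurface}, J. Algebraic Geom. 16 (2007), 547--597.

\bibitem{GabberLi} O.~Gabber and S.~Li, \emph{Bounding crystalline torsion from \'etale torsion}, arXiv:2506.13543.

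\bibitem{Giraud} J.~Giraud, \emph{Cohomologie non ab\'elienne}, Springer, 1971.

\bibitem{GM} M.~Goresky and R.~MacPherson, \emph{Stratified Morse theory}, Springer, 1988.

\bibitem{KreschVistoli} A.~Kresch and A.~Vistoli, \emph{On coverings of Deligne--Mumford stacks and surjectivity of the Brauer map}, Bull. London Math. Soc. 36 (2004), 188--192.

\bibitem{LiLiu} S.~Li and T.~Liu, \emph{On the $u^\infty$-torsion submodule of prismatic cohomology}, arXiv:2204.03411.

\bibitem{Milne} J.~S. Milne, \emph{\'Etale cohomology}, Princeton University Press, 1980.

\bibitem{OortMumford} F.~Oort and D.~Mumford, \emph{Deformations and liftings of finite, commutative group schemes}, Invent. Math. 5 (1968), 317--334.

\bibitem{Raynaud1974} M.~Raynaud, \emph{Sch\'emas en groupes de type $(p,\dots,p)$}, Bull. Soc. Math. France 102 (1974), 241--280.

\bibitem{Raynaud1979} M.~Raynaud, \emph{``$p$-torsion'' du sch\'ema de Picard}, Ast\'erisque 64 (1979), 87--148.

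\bibitem{Serre} J.-P. Serre, \emph{Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$}, Symposium internacional de topolog\'ia algebraica, Mexico, 1958, 24--53.

\bibitem{Suh} J.~Suh, \emph{Plurigenera of general type surfaces in mixed characteristic}, Compos. Math. 144 (2008), 1214--1226.

\bibitem{Zimmermann} L.~Zimmermann, \emph{The torsion in the cohomology of wild elliptic fibers}, arXiv preprint, 2019.

\end{thebibliography}

\end{document}
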